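# Choosing sides: a polylogarithmic approximation for planarization, and the approximability of the rectilinear crossing number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $O(\log^3 n)$-approximation for deleting a minimum-weight set of vertices, or of edges, to make a graph planar. For general graphs, the best previous polynomial-time ratio was $n^\varepsilon$, for unweighted vertex deletion. We also prove that the rectilinear crossing number is NP-hard to approximate within $n^{1-\varepsilon}$. Our planarization algorithm approximates it within $O(n\log^3 n)$, so this exponent is optimal.

## 1. Introduction

### Previous results

**Planarization.** Vertex planarization asks for a minimum set of vertices whose deletion leaves a planar graph. Edge planarization is defined analogously. Fomin, Lokshtanov, Misra and Saurabh [9] gave constant-factor approximations for hitting the minors in any finite family that contains a planar graph. They singled out $\{K_5,K_{3,3}\}$ as an open case. Agrawal et al. [1] raised the weighted problem for families with no planar member.

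The best previous bounds that I know of are these.

- For unweighted vertex planarization, Kawarabayashi and Sidiropoulos [14] obtain ratio $O(n^\varepsilon)$ in time $n^{O(1/\varepsilon)}$, and ratio $O(\log^{32}n)$ in time $n^{O(\log n/\log\log n)}$. Jansen and Włodarczyk [13] obtain analogous ratios in terms of the optimum.
- For maximum degree $\Delta$, polynomial time gives $O(\Delta^3\log^{3.5}n)$ for vertices and $O(\Delta^4\log^{3.5}n)$ for edges ([15], as quoted in [8]).

**Rectilinear crossing number.** Let $\mathrm{cr}(G)$ be the minimum number of crossings in a drawing of $G$, and let $\overline{\mathrm{cr}}(G)$ be the minimum over straight-line drawings. Hardness of approximating $\mathrm{cr}$ transfers to $\overline{\mathrm{cr}}$ by subdividing edges. Cabello [6] proved APX-hardness. Bonnet's recent preprint on minimum linear arrangement [5], combined with the Garey–Johnson reduction [10], gives hardness for every constant factor. I know of no previous polynomial-factor hardness. For unbounded degrees, [8] reports that no nontrivial approximation is known even for $\mathrm{cr}$.

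### New results

**Theorem 1.** Weighted vertex planarization and weighted edge planarization have deterministic polynomial-time $O(\log^3 n)$-approximations on all graphs. The guarantee holds relative to the linear program for fractionally hitting all nonplanar subgraphs.

This improves all the ratios in $n$ listed above, including the quasi-polynomial-time and bounded-degree ones.

**Theorem 2.**

1. For every $\varepsilon>0$, approximating $\overline{\mathrm{cr}}$ within $n^{1-\varepsilon}$ is NP-hard.
2. In polynomial time one can find a straight-line drawing of any graph $G$ with $O(n\log^3 n)\cdot\mathrm{cr}(G)$ crossings. This approximates both $\mathrm{cr}$ and $\overline{\mathrm{cr}}$ within $O(n\log^3 n)$.

The proof also shows that *geometric partial planarity* is NP-hard. This problem asks for a straight-line drawing in which prescribed edges are uncrossed. Its complexity is Open Problem 2 of Angelini et al. [2].

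### The idea

Klawitter, Klesen, Niederer and Wolff [16] prove hardness of drawing gene trees inside species trees as follows. Each binary decision is a choice of side of a fixed obstacle. Interlacing parts are forced onto opposite sides, and thickened parts make the relevant crossings outweigh all others. The drawing problem thereby becomes Max-Cut.

We use this correspondence in both directions, with a cycle as the obstacle. For Theorem 2 we thicken the cycle, and straightness imposes a not-all-equal constraint on the choices of side. For Theorem 1 we find a separating cycle that the linear program can afford to make undeletable. Choosing sides of it is then a bipartization problem, which can be approximated.

Several classical tools enter the proofs:

- the bridge criterion for planarity of Tutte and of Auslander and Parter;
- region growing, due to Leighton and Rao and to Garg, Vazirani and Yannakakis [11];
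- Bartal's choice of a densest ball [3];
- the separator arguments of Lipton and Tarjan and of Plotkin, Rao and Smith, which inspired Lemma 7;
- Thomassen's obstruction to straightening a drawing [19], and Bienstock and Dean's use of thick edges to separate $\overline{\mathrm{cr}}$ from $\mathrm{cr}$ [4].

## 2. Preliminaries

Graphs are simple. We call a vertex set connected or planar if the subgraph it induces is.

### Sides of a cycle

Let $C$ be a cycle, and let $A,A'$ be disjoint connected sets avoiding $C$. They **overlap** if one of the following holds:

- they have three common neighbours on $C$;
- there are distinct vertices $a,b,a',b'$ in this cyclic order on $C$, with $a,a'$ adjacent to $A$ and $b,b'$ adjacent to $A'$.

We use two standard facts about bridges of a cycle (see [18]).

**(F1)** In a plane embedding, overlapping sets lie on opposite sides of $C$.

**(F2)** Suppose that $C$ is chordless, that $B\cup V(C)$ is planar for every component $B$ of $G-C$, and that the overlap graph of these components is bipartite. Then $G$ is planar.

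### Lengths and region growing

An **instance** is a graph $G=(V,E)$ with rational vertex weights $w>0$ and rational vertex lengths $\ell\ge0$. Throughout, $n\ge 2$ is an upper bound on $|V|$. A vertex is **active** if its length is positive. Put
$$\mathrm{vol}=\sum_v w(v)\ell(v).$$

The length of a path is the sum of the lengths of all its vertices, including both ends. For $R\subseteq V$, let $d_R$ be the resulting distance in $G[R]$, and let $B_R(c,t)=\{v\in R:d_R(c,v)\le t\}$. The diameter and the radius $\mathrm{rad}(A)$ of a connected set $A$ are always measured with $d_A$. A nonempty ball $B_R(c,t)$ is connected, with radius at most $t$ and diameter at most $2t$.

When $\mathrm{vol}>0$, define
$$\mu(v)=w(v)\ell(v)+\mathrm{vol}/|V|,\qquad \lambda=\ln(2n).$$
Then $\mu(V)=2\,\mathrm{vol}$, $\lambda\ge1$, and $\ln(\mu(V)/\mu(v))\le\lambda$ for every $v$.

All constructions below run in deterministic polynomial time.

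**Lemma 3.** Let $c\in R\subseteq V$ and $\rho>0$, with $\ell(c)\le\rho$. One can find a ball $B=B_R(c,t)$ with $t\in[\rho,2\rho]$ whose set $\partial B$ of neighbours in $R\setminus B$ consists of active vertices and satisfies
$$\rho\, w(\partial B)\le \mu(B\cup\partial B)\ln\frac{\mu(R)}{\mu(B_R(c,\rho))}\le\lambda\,\mu(B\cup\partial B).$$

*Proof.* Write $d(v)=d_R(c,v)$ and $B_t=B_R(c,t)$. For $t\ge\rho$, we have $v\in\partial B_t$ exactly when $d(v)-\ell(v)\le t<d(v)$. Such a vertex is active. Put
$$f(t)=\mu(B_t)+\sum_{v\in\partial B_t}w(v)\bigl(t-d(v)+\ell(v)\bigr).$$
Then $\mu(B_t)\le f(t)\le\mu(B_t\cup\partial B_t)$. The function $f$ is piecewise linear with slope $w(\partial B_t)$, and all its jumps are upward. Hence
$$\int_\rho^{2\rho}\frac{w(\partial B_t)}{\mu(B_t\cup\partial B_t)}\,dt\le\ln\frac{f(2\rho)}{f(\rho)}\le\ln\frac{\mu(R)}{\mu(B_\rho)}.$$
Among the at most $n$ distinct balls, choose one that minimizes the integrand. ∎

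To **carve at $c$** means to take this ball $B$, delete $\partial B$, and replace $R$ by $R\setminus(B\cup\partial B)$.

**Lemma 4.** Given $\gamma>0$, one can find either an odd cycle of length less than $\gamma$, or a set $Z$ of active vertices such that $G-Z$ is bipartite and $w(Z)=O(\gamma^{-1}\log n)\,\mathrm{vol}$.

*Proof.* If $\mathrm{vol}=0$, test bipartiteness. Otherwise let $\rho=\gamma/5$. Delete the vertices longer than $\rho$, then carve at arbitrary vertices until nothing is left. The deleted weight is at most $(1+2\lambda)\mathrm{vol}/\rho$, and the surviving components are the carved balls.

If some ball is not bipartite, a shortest-path tree from its centre and one further edge contain an odd cycle. This cycle has length at most $4\rho<\gamma$. ∎

## 3. Choosing sides of an undeletable cycle

A component of $G-C$ may be far too expensive to delete entirely. We therefore first prepare a hierarchy of ways to split it.

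**Lemma 5.** One can find a rooted forest of at most $2n$ connected sets, called **clusters**, with the following properties.

1. The roots are the components of $G$, and clusters of radius zero are leaves.
2. Every cluster $A$ of positive radius has a nonempty set $S_A\subseteq A$ of active vertices. Its children are the components of $G[A]-S_A$.
3. Summing over the clusters of positive radius,
$$\sum_A\mathrm{rad}(A)\,w(S_A)\le32\lambda\,\mathrm{vol}.$$

*Proof.* To split a cluster $A$ of positive radius, put $\rho=\mathrm{rad}(A)/4$. Place the vertices of $A$ longer than $\rho$ in $S_A$, and let $R$ be the rest of $A$. While $R\neq\emptyset$, choose $c\in R$ maximizing $\mu(B_R(c,\rho))$ and carve at $c$. The ball $B$ becomes a child of $A$, and $\partial B$ joins $S_A$. Write $m(B)$ for the maximum attained by $c$.

Every child has at most half the radius of its parent. Children are therefore proper subsets of their parents. It follows that $S_A\ne\emptyset$ and that there are at most $2n$ clusters.

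Let $B'$ be a child of $B$. It has radius at most $\rho$ and lies in the set $R$ from which $B$ was carved. So it lies in some ball $B_R(c',\rho)$, and the choice of $c$ gives
$$\mu(B')\le m(B).\tag{1}$$

We pay for $\mathrm{rad}(A)w(S_A)=4\rho\,w(S_A)$ by charging vertices of $A$. A vertex $v$ longer than $\rho$ is charged $4\mu(v)$. A vertex $v\in B\cup\partial B$ is charged $4\mu(v)\ln(\mu(A)/m(B))$. By Lemma 3 these charges suffice. While $A$ is split, each vertex $v$ is charged at most once, and by at most $4\lambda\mu(v)$.

Let $A_0\supset\dots\supset A_k$ be the clusters containing $v$. For $j\le k-2$, inequality (1) bounds the charge at $A_j$ by
$$4\mu(v)\ln\frac{\mu(A_j)}{\mu(A_{j+2})}.$$
These terms telescope to at most $8\lambda\mu(v)$. The last two clusters contribute at most another $8\lambda\mu(v)$. Summing over $v$ proves property 3. ∎

**Lemma 6.** Let $C$ be a cycle of length zero. One can find either

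- a nonplanar set $K$ with $\ell(K)<1/2$, or
- a set $D$ of active vertices with $w(D)=O(\log^2 n)\,\mathrm{vol}$, such that the components of $G-C-D$ have a bipartite overlap graph.

*Proof.* Apply Lemma 5 to $G-C$. Let $\Gamma$ be the graph whose nodes are all the clusters, at all levels. Two clusters are adjacent if they are disjoint and overlap. Give the node $A$ length $\mathrm{rad}(A)$ and weight $w(S_A)$, or weight $1$ if its radius is zero. The volume of $\Gamma$ is $O(\log n)\,\mathrm{vol}$. Apply Lemma 4 to $\Gamma$ with $\gamma=1/12$.

*Suppose it returns an odd cycle $A_1,\dots,A_k$.* Each overlap is witnessed by at most three edges from each of the two clusters to $C$. So the two overlaps involving $A_i$ use at most six vertices of $A_i$. Join these vertices to a centre of $A_i$ by shortest paths inside $A_i$. This gives a connected set $A_i'\subseteq A_i$ of length at most $6\,\mathrm{rad}(A_i)$.

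The set $K=V(C)\cup\bigcup_i A_i'$ has length less than $1/2$. In a plane embedding of $G[K]$, each $A_i'$ would lie on one side of $C$. Cyclically consecutive sets are disjoint and overlap, so by (F1) their sides would alternate. This is impossible because $k$ is odd. Hence $K$ is nonplanar. (The argument does not need nonconsecutive sets to be disjoint.)

*Suppose it returns a set $Z$ of clusters.* These clusters have positive radius and total weight $O(\log^2 n)\,\mathrm{vol}$. Start with the root clusters. While some current cluster $A$ belongs to $Z$, add $S_A$ to $D$ and replace $A$ by its children.

At the end, the current clusters are exactly the components of $G-C-D$, and none belongs to $Z$. Their overlap graph is an induced subgraph of $\Gamma-Z$, so it is bipartite. Finally, $w(D)\le\sum_{A\in Z}w(S_A)$. ∎

## 4. Finding a short separating cycle

A **ring** is a cycle, a single edge, a single vertex, or the empty graph.

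**Lemma 7.** Suppose there are $M\ge1$ active vertices, and let $r>0$. One can find either

- a nonplanar set $K$ with $\ell(K)\le10r$, or
- a ring $C$ with $\ell(C)\le7r$, and a set $D$ of active vertices disjoint from $C$, such that $w(D)=O(r^{-1}\log n)\,\mathrm{vol}$ and every component of $G-C-D$ has at most $3M/4$ active vertices.

*Proof.* Call a set **large** if it has more than $3M/4$ active vertices. Put $\rho=r/4$. Initially, $D$ consists of the vertices longer than $\rho$.

**Trimming.** To *trim* a set $R\subseteq V\setminus D$, repeat the following while some component of $G[R]$ has diameter greater than $r$. Take two of its vertices at distance greater than $r$. Their balls of radius $2\rho$ are disjoint, so one of the balls has at most $M/2$ active vertices. Carve at its centre, and add the deleted boundary to $D$.

The **pieces** are the carved balls and the components left at the end. They are the components of the original set minus $D$. Every piece has diameter at most $r$, and no carved ball is large.

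Start with $C=\emptyset$ and trim $V\setminus D$. We maintain this invariant:

> $C$ is a ring in $G-D$ of length at most $7r$, and the large component of $G-C-D$, if there is one, has diameter at most $r$.

If there is no large component, stop. Otherwise let $X$ be that component, and let $N$ be its set of neighbours on $C$.

**Case 1: $N$ is empty or lies on a path in $C$ of length at most $6r$.**

If $|N|\le1$, let $Q$ be a single vertex of $X$, adjacent to the vertex of $N$ if there is one. Let $C'$ be the vertex or edge on $N\cup Q$.

If $|N|\ge2$, shorten the path so that its ends $a,b$ belong to $N$. Let $Q$ be a shortest path in $X$ from a neighbour of $a$ to a neighbour of $b$. The two paths form a cycle $C'$ of length at most $7r$.

Now trim $X\setminus Q$. Since $N\cup Q\subseteq V(C')$, every piece is a component of $G-C'-D$. A large component of this graph meets $X$, so it is one of the pieces. Replace $C$ by $C'$.

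**Case 2: otherwise.**

Here $C$ is a cycle, $\ell(C)>6r$, and $|N|\ge2$. Every open arc between consecutive vertices of $N$ has length less than $r$, since otherwise its complement would put us in Case 1.

Fix $a\in N$. Walk around $C$ to the first $b\in N$ for which the open arc $I_1$ traversed from $a$ to $b$ has length at least $r$. This happens within one full turn, since $\ell(C-a)>5r$. By the choice of $b$,
$$\ell(I_1)<r+\rho+r<3r.$$
Thus $b\ne a$, and the other open arc $I_2$ has length greater than $6r-3r-2\rho>r$.

Let $I_0$ be a shortest path in $X$ from a neighbour of $a$ to a neighbour of $b$. Then $\ell(I_0)\le r$. The nonempty paths $I_0,I_1,I_2$ are the interiors of three internally disjoint $a$–$b$ paths. Let $\Theta$ be the union of these three paths, so $\ell(\Theta)\le8r$. Each of the three cycles $C_i=\Theta-I_i$ has length at most $7r$.

Trim $X\setminus I_0$. All neighbours of a piece lie in $D\cup V(\Theta)$.

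Suppose some piece has neighbours in each of $I_0,I_1,I_2$. Two shortest paths inside it form a connected set $P$ of length at most $2r$ that is adjacent to all three. The branch sets $\{a\},\{b\},P$ and $I_0,I_1,I_2$ form a $K_{3,3}$ minor. Return $K=V(\Theta)\cup P$.

Otherwise assign to every piece a *type* $i$ such that it has no neighbour in $I_i$. A piece of type $i$ is a component of $G-C_i-D$. Let $Y_i$ be the union of the pieces of type $i$. Add $I_0$ and the newly deleted vertices to $Y_1$. The sets $Y_0,Y_1,Y_2$ partition $X$, so some $Y_i$ has more than $M/4$ active vertices.

A large component of $G-C_i-D$ must meet this $Y_i$. The extra vertices added to $Y_1$ lie in $V(C_1)\cup D$. So the component meets a piece of type $i$, and therefore equals that piece. Replace $C$ by $C_i$.

**Termination and cost.** In both cases the new large component, if there is one, is a piece properly contained in $X$. So the invariant is preserved, and there are at most $n$ iterations.

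Every later trimming takes place inside the large piece, which is not a carved ball. Hence the sets $B\cup\partial B$ carved during the whole procedure are pairwise disjoint. Lemma 3 gives $w(D)\le(1+2\lambda)\mathrm{vol}/\rho$. ∎

## 5. Proof of Theorem 1

**Proposition 8.** Suppose every cycle of $G$ is chordless. One can find either a nonplanar set $K$ with $\ell(K)<1$, or a set $D$ of active vertices such that $G-D$ is planar and $w(D)=O(\log^3 n)\,\mathrm{vol}$.

*Proof.* Fix $h=\lfloor\log_{4/3}n\rfloor+1$ and $r=1/(20h)$. We run the following recursive procedure on induced subgraphs $H$ of $G$, starting with $G$ itself. If any step finds a nonplanar set, the whole algorithm stops and returns that set.

1. If $H$ has no active vertex, test its planarity. Return the empty deletion set or report the nonplanar set $V(H)$.
2. Apply Lemma 7 to obtain $C$ and $D_1$. Delete $D_1$ and reset the lengths on $C$ to zero.
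3. For every component $B$ of $H-C-D_1$, recurse on $H[B\cup V(C)]$ and delete the set returned.
4. If $C$ is a cycle, apply Lemma 6 to the remaining graph and delete the set returned.

*Planarity.* Only active vertices are deleted, so $C$ survives steps 3 and 4. After step 3, every component outside $C$ is planar together with $C$. Further deletions preserve this property. If $C$ is a cycle, step 4 and (F2) show that the result is planar. Otherwise the result consists of planar graphs glued along a clique of at most two vertices, so it is planar too.

*Depth and cost.* A call at depth $j$ has at most $(3/4)^jn$ active vertices. Steps 2–4 therefore occur only at depths $0,\dots,h-1$. Calls at the same depth have disjoint sets of active vertices. Hence there are polynomially many calls, and the volumes at each depth sum to at most $\mathrm{vol}$.

Steps 2 and 4 each cost $O(\log^2 n)$ times the volume of their call. The total cost is $O(\log^3 n)\,\mathrm{vol}$.

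*Reported sets.* A reported set $K$ is nonplanar in $G$ and has current length at most $\max(10r,1/2)=1/2$. Its vertices whose lengths were reset lie on the rings of the current call and its ancestors. There are at most $h$ such rings, and resetting one removed total length at most $7r$. So the original length of $K$ is at most
$$\tfrac12+7rh=\tfrac{17}{20}<1.\qquad∎$$

*Proof of Theorem 1.* Delete any items of weight zero. We may then assume that the weights are positive integers and that the graph is nonplanar.

Subdivide every edge once. The resulting graph $G'$ has $O(n^2)$ vertices, and all its cycles are chordless. Let $U$ be the set of original vertices for vertex planarization, or the set of subdivision vertices for edge planarization. In both cases we seek a minimum-weight $D\subseteq U$ with $G'-D$ planar. The linear program is
$$\tau^*=\min\Bigl\{w\cdot x:\ x\in[0,1]^U,\ \ x(K\cap U)\ge1\text{ for all nonplanar }K\subseteq V(G')\Bigr\}.$$
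We have $1\le\tau^*\le\mathrm{OPT}$.

Given any rational $x\in[0,1]^U$, use lengths $x$ on $U$. Give all other vertices length $0$ and weight $1$. Proposition 8 returns either a violated constraint or a solution $D\subseteq U$ of weight $O(\log^3 n)\,w\cdot x$.

We finish with the round-or-cut method of Carr, Fleischer, Leung and Phillips [7]. For $\tau=1,2,4,\dots$, run the ellipsoid method [12] on the feasible region intersected with $w\cdot x\le\tau$. At each query point, first check this inequality and the box constraints. If they hold, apply Proposition 8. Stop as soon as it returns a solution.

Until that happens, the answers are those of a valid separation oracle. So for each $\tau$, in polynomial time, we either obtain a solution of weight $O(\tau\log^3 n)$ or certify that $\tau<\tau^*$. We succeed with some $\tau\le2\tau^*$. ∎

## 6. Proof of Theorem 2

As usual, vertices are drawn as distinct points, and no edge passes through a vertex.

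### The algorithm

Let $G$ have $m$ edges. If $m\ge4n$, the crossing lemma of Ajtai, Chvátal, Newborn and Szemerédi and of Leighton gives $\mathrm{cr}(G)\ge m^3/(64n^2)$. Any straight-line drawing in general position then has at most $m^2/2\le8n\,\mathrm{cr}(G)$ crossings.

Now let $m<4n$. Deleting one edge per crossing of an optimal drawing leaves a planar graph. So Theorem 1 finds a planarizing set $F$ of $O(\log^3 n)\,\mathrm{cr}(G)$ edges. Draw $G-F$ with straight lines, without crossings and in general position. Then add the edges of $F$ as segments. The drawing has at most $m|F|=O(n\log^3 n)\,\mathrm{cr}(G)$ crossings. This proves part 2.

### The reduction

We reduce from monotone not-all-equal 3-SAT, which is NP-complete [17]. The input $\Phi$ is a list of triples of variables. The question is whether some assignment of signs $\pm1$ makes no triple constant. Let $L$ be the number of variables plus the number of triples.

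We build a graph $G_\Phi$ with **frame edges** and **thin edges**.

**Variable gadgets.** For each variable $p$, the frame contains a path $a_1a_2a_3a_4$, a vertex $p^+$ adjacent to $a_1,a_3$, and a vertex $p^-$ adjacent to $a_2,a_4$.

**Clause gadgets.** For each triple $(p,q,s)$, take **two copies** of the following gadget.

- Its frame edges form a path $u\,c_1c_2c_3c_4\,v$ with four pendant edges $c_it_i$.
- It has thin edges $vt_1$, $vt_2$, $ut_3$ and $ut_4$.
- Four **wires** join $t_1,t_2,t_3,t_4$ to $p^+,q^-,s^+,q^-$, respectively. A wire is a path of three thin edges with two new inner vertices.

Finally, use further frame edges to concatenate the paths of all the gadgets, and close them into a cycle $C$ through two new vertices. The graph has size $O(L)$ and at most $32L$ thin edges.

**Lemma 9.** If $\Phi$ is satisfiable, then $G_\Phi$ has a straight-line drawing in which no frame edge is crossed.

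*Proof.* Let $\alpha$ be a satisfying assignment. Place the gadgets from left to right in disjoint vertical strips, in their order on $C$. We use local abscissae in each strip.

In a variable gadget put $a_i=(i,0)$, $p^+=(2,\alpha(p))$ and $p^-=(3,-\alpha(p))$.

In a clause gadget put
$$(\sigma_1,\sigma_2,\sigma_3,\sigma_4)=(\alpha(p),-\alpha(q),\alpha(s),-\alpha(q)).$$
Since the triple is not constant, $\sigma_1=\sigma_2$ or $\sigma_3=\sigma_4$. A left–right reflection of the gadget exchanges these two cases, so assume $\sigma_3=\sigma_4$. With $(\eta_1,\eta_2,\eta_3,\eta_4)=(12,6,1,1)$, put
$$u=(0,25\sigma_3),\quad c_i=(i,\sigma_i(\eta_i-1)),\quad t_i=(i,\sigma_i\eta_i),\quad v=(5,0).$$

At abscissa $j\in\{1,2,3,4\}$, the frame of this gadget has absolute height at most $\eta_j$. The table gives the height of the edge from $u$ or $v$ to $t_i$, multiplied by $\sigma_i$.

| abscissa $j$ | 1 | 2 | 3 | 4 |
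|---|---|---|---|---|
| frame bound $\eta_j$ | 12 | 6 | 1 | 1 |
| $vt_1$ | end | 9 | 6 | 3 |
| $vt_2$ | | end | 4 | 2 |
| $ut_3$ | 17 | 9 | end | |
| $ut_4$ | 19 | 13 | 7 | end |

Every intermediate entry exceeds the frame bound, and $t_i$ lies strictly on side $\sigma_i$ of $c_i$. By linearity between integer abscissae, these four edges meet the frame only at their ends.

Put the two closing vertices of $C$ at height $-100$, directly below the leftmost and rightmost vertices. Both ends of the wire from $t_i$ lie on side $\sigma_i$ of the concatenated path. Draw this wire vertically to height $50\sigma_i$, then horizontally, then vertically to its other end. It meets the frame only at its ends.

Every frame edge is now disjoint from all nonadjacent edges, and meets adjacent edges only in their common vertex. This property survives small perturbations. Perturb the vertices into general position, which also removes any coincidences among the wires. ∎

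**Lemma 10.** Suppose $G_\Phi$ has a drawing in which the thin edges are straight and the frame edges are uncrossed polygonal arcs. Then $\Phi$ is satisfiable.

*Proof.* The cycle $C$ is drawn as a simple closed curve. By (F1), $p^+$ and $p^-$ lie on opposite sides of it. Put $\alpha(p)=1$ if $p^+$ is outside $C$, and $\alpha(p)=-1$ otherwise. The two ends of each wire lie on the same side of $C$.

Suppose that some triple is constant under $\alpha$. In both of its gadgets, $t_1,t_2$ then lie on opposite sides of $C$, and so do $t_3,t_4$.

Let $o$ be an extreme point of the convex hull of the drawn frame. It is a point of the frame. The frame parts of the two gadgets are disjoint, so we can choose a gadget whose frame part $T$ does not contain $o$.

Let $i\in\{1,2\}$ and $j\in\{3,4\}$ be such that $t_i,t_j$ are inside $C$. The paths $v\,t_i\,c_i$ and $u\,t_j\,c_j$ run inside $C$ and have alternating ends on $C$. So they cross. Frame edges are uncrossed, so the segments $vt_i$ and $ut_j$ cross at a point $z$ inside $C$. Likewise, the other two thin edges at $u$ and $v$ cross at a point $z'$ outside $C$.

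The quadrilateral $Q=u\,z\,v\,z'$ is simple and meets the frame only in $u$ and $v$. Removing $u,v$ from the drawn frame leaves two connected parts: $T\setminus\{u,v\}$, and a part containing $o$. At $u$, the curve $Q$ passes from the inside of $C$ to the outside. The two arcs of $C$ therefore leave $u$ on different sides of $Q$, and the two parts lie on different sides of $Q$.

All corners of $Q$ lie in the convex hull of the frame, so the extreme point $o$ is not inside $Q$. Hence $T\setminus\{u,v\}$ is inside $Q$. In particular, $t_1,\dots,t_4$ are inside $Q$.

The segment $zt_j$ extends the side $uz$ beyond $z$. It lies inside $C$, so it misses the sides $uz'$ and $z'v$. It meets the other two sides only at $z$. Since it ends inside $Q$, it leaves $z$ into the interior of $Q$. The interior angle of $Q$ at $z$ therefore exceeds $\pi$.

The same argument applies at $z'$. But the interior angles of a simple quadrilateral sum to $2\pi$, a contradiction. ∎

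Lemmas 9 and 10 prove that geometric partial planarity is NP-hard.

### Thickening the frame

Fix $\varepsilon\in(0,1)$, and put $k=\lceil3/\varepsilon\rceil$ and $W=L^k$. Obtain $G^*$ from $G_\Phi$ by replacing every frame edge with $W$ internally disjoint paths of two edges. The graph $G^*$ is simple and has $n=O(L^{k+1})$ vertices.

Suppose $\Phi$ is satisfiable. In the drawing of Lemma 9, place the $W$ new vertices of each frame edge on a sufficiently short perpendicular segment through its midpoint. Only thin edges cross in the resulting drawing, so
$$\overline{\mathrm{cr}}(G^*)\le(32L)^2.$$

Conversely, suppose $G^*$ has a straight-line drawing with fewer than $W/2$ crossings. Then fewer than $W$ edges are crossed. For every frame edge, one of its $W$ paths is therefore entirely uncrossed. Keeping only these paths and the thin edges gives a drawing as in Lemma 10, so $\Phi$ is satisfiable. Thus, if $\Phi$ is unsatisfiable,
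$$\overline{\mathrm{cr}}(G^*)\ge W/2.$$

The ratio between the two bounds is $L^{k-2}/2048$. Since $k-2>(k+1)(1-\varepsilon)$, it exceeds $n^{1-\varepsilon}$ for all sufficiently large $L$. This proves part 1 of Theorem 2. ∎
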